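\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\def\CC{{\mathcal C}}
\def\SSS{{\mathcal S}}
\def\TT{{\mathcal T}}
\DeclareMathOperator{\ex}{ex}
\def\exrlin{{\ex_r^{{\rm lin}}}}
\def\extrilin{{\ex_3^{{\rm lin}}}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\begin{document}
\title[The leading constant for a forbidden cycle]
{The leading constant for graphs and hypergraphs\\ without a cycle of a given length}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a 3-uniform hypergraph on $n>n_0(k)$ vertices with no Berge cycle of length $2k+1$, or with none of length $2k$, has at most $(\frac14k^{3/2}+O(k))n^{1+1/k}$ hyperedges. The best earlier coefficient was $O(k^{3/2}\sqrt{\log k})$, and the constant $\frac14$ cannot be lowered without improving the Moore bound. We prove the corresponding result for every uniformity. The main step is the bound $\ex(n,C_{2k})\le(\frac12\sqrt{k-1}+o(1))n^{1+1/k}$. Its bipartite version gives $\ex(n,4n,C_{10})=(4+o(1))n^{6/5}$.
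\end{abstract}

\maketitle

\section{Counting edges and cliques}\label{sec-intro}

For graphs $G$ and $H$ let $N(G\,;H)$ be the number of copies of $H$ in $G$, and let $N(n,F\,;H)$ be its maximum over all $F$-free graphs $G$ on $n$ vertices. Thus $\ex(n,F)=N(n,F\,;K_2)$ is the Tur\'an number. Its analogue for bipartite graphs with parts of sizes $m$ and $n$ is denoted by $\ex(m,n,F)$. We write $\CC_{2k}$ for the family of cycles of length at most $2k$, and $t_\ell(n)$ for $N(n,C_\ell\,;K_3)$.

Bondy and Simonovits~\cite{BS} proved that $\ex(n,C_{2k})=O(kn^{1+1/k})$. The constant was lowered by Verstra\"ete~\cite{V} and Pikhurko~\cite{P}, and Bukh and Jiang~\cite{BJ} made it sublinear in $k$. The best bounds, due to Pikhurko and to He~\cite{He}, respectively, are
\begin{align}
\ex(n,C_{2k})&\le (k-1)n^{1+1/k}+16(k-1)n,\label{pik}\\
\ex(n,C_{2k})&\le \bigl(16\sqrt{5k\log k}+o(1)\bigr)n^{1+1/k}.\label{he}
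\end{align}
In Sections~\ref{sec-walks} and~\ref{sec-edges} we improve both.

\begin{thm}\label{thm-graph}
For fixed $k\ge4$ and $n\to\infty$,
\begin{equation}\label{eq-graph}
\ex(n,C_{2k})\le\Bigl(\tfrac12(k-1)^{\lfloor k/2\rfloor/k}+o(1)\Bigr)n^{1+1/k}.
\end{equation}
If $k$ is odd and $m=\Theta(n)$, then
\begin{equation}\label{eq-bip}
\ex(m,n,C_{2k})\le\Bigl((k-1)^{\frac{k-1}{2k}}+o(1)\Bigr)(mn)^{\frac{k+1}{2k}}.
\end{equation}
\end{thm}

For $C_8$ and $C_{10}$ the coefficient in~\eqref{eq-graph} is below $0.871$, where~\eqref{pik} gives $3$ and $4$. The case $k=3$ of~\eqref{eq-bip} is a theorem of F\"uredi, Naor and Verstra\"ete~\cite{FNV}. For larger $k$ the bound was known with the coefficient $2k-3$, see~\cite{NV}.

Bollob\'as and Gy\H ori~\cite{BG} found the order of magnitude of $t_5(n)$, and Cui, Gy\H ori, Zhang and Zhu~\cite{CGZZ} recently found its asymptotics. Longer odd cycles were first treated by Gy\H ori and Li~\cite{GLi}. The best general estimates are those of F\"uredi and \"Ozkahya~\cite{FO} and of Alon and Shikhelman~\cite{AS},
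\[
t_{2k}(n)\le\frac{2k-3}{3}\ex(n,C_{2k}),\qquad
t_{2k+1}(n)\le\frac{16(k-1)}{3}\ex(\lceil n/2\rceil,C_{2k}).
\]
Theorem~\ref{thm-graph} turns these into bounds with coefficients about $\frac13k^{3/2}$ and $\frac43k^{3/2}$. In Section~\ref{sec-cliques} we reduce both to $\frac14k^{3/2}$, and we count larger cliques as well.

\begin{thm}\label{thm-clique}
For $r\ge3$, $k\ge5$, $\ell\in\{2k,2k+1\}$ and $n>n_0(k,r)$,
\begin{equation}\label{eq-clique}
N(n,C_\ell\,;K_r)\le\Bigl(\frac{k^{r-3/2}}{2(r-1)!}+15k^{r-2}\Bigr)n^{1+1/k}.
\end{equation}
\end{thm}

To compare these results with lower bounds, we use the blow-up construction of Lazebnik, Ustimenko and Woldar~\cite{LUW} and Gy\H ori and Li~\cite{GLi}. Take a $\CC_{2k}$-free bipartite graph $G_0$ with parts $X$ and $Y$. Replace each vertex of $X$ by a clique of $k-1$ copies, each with the same neighbors in $Y$. A cycle of length at most $2k+1$ in the new graph projects to a closed walk of length at most $2k$ in $G_0$, and this walk traces a tree. The vertices of $Y$ are visited at most once, so they can only be leaves. Hence the cycle meets a single clique and has length at most $2k-2$. So the new graph contains neither $C_{2k}$ nor $C_{2k+1}$.

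Let $k=5$ and let $G_0$ be the incidence graph of a generalized hexagon~\cite{Ben}. Omitting the edges inside the cliques and using the density of the primes, we see that~\eqref{eq-bip} is attained.

\begin{cor}\label{cor-ten}
$\ex(n,4n,C_{10})=(4+o(1))n^{6/5}$.
\end{cor}

For general $k$ we take $|Y|=k|X|$. (He~\cite{He} pointed out that such an unbalanced choice makes $\sqrt k$ a barrier for~\eqref{he}.) Put
\[
\beta_k:=\limsup_{m\to\infty}\frac{\ex(m,km,\CC_{2k})}{\sqrt k\,m^{1+1/k}}.
\]
The Moore bound for bipartite graphs~\cite{Hoo} gives $\beta_k\le k^{1/(2k)}$, which tends to $1$. The blow-up has at most $2k|X|$ vertices and at least $\binom{k-1}{r-1}e(G_0)$ copies of $K_r$. So for fixed $r\ge2$, $\ell\in\{2k,2k+1\}$ and $k\to\infty$,
\begin{equation}\label{eq-lower}
\limsup_{n\to\infty}\frac{N(n,C_\ell\,;K_r)}{n^{1+1/k}}\ge(1-o(1))\,\beta_k\,\frac{k^{r-3/2}}{2(r-1)!}.
\end{equation}
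Thus the leading constants in~\eqref{eq-graph} and~\eqref{eq-clique} are best possible as $k\to\infty$, unless $\beta_k$ stays bounded away from $1$. That would improve the Moore bound on the number of vertices by a factor exponential in $k$. We stress that this optimality is conditional. For $k\notin\{2,3,5\}$ it is not even known whether $\ex(n,C_{2k})$ has order $n^{1+1/k}$, and we do not settle that question.

\section{Berge cycles}\label{sec-berge}

A \emph{Berge cycle} of length $\ell$ consists of distinct vertices $v_1,\dots,v_\ell$ and distinct hyperedges $H_1,\dots,H_\ell$ with $v_i,v_{i+1}\in H_i$, the indices taken modulo $\ell$. Let $\ex_r(n,C^{(r)}_\ell)$ be the largest number of hyperedges in an $r$-uniform hypergraph on $n$ vertices with no such cycle. Let $\exrlin(n,C^{(r)}_\ell)$ be the same maximum over \emph{linear} hypergraphs, in which two hyperedges share at most one vertex.

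Gy\H ori and Lemons~\cite{GL1,GL2} proved that $\ex_r(n,C_\ell^{(r)})=O_{k,r}(n^{1+1/k})$ for $\ell\in\{2k,2k+1\}$. For $r=3$ and $\ell=2k+1$ their coefficient is $4k^4$. F\"uredi and \"Ozkahya~\cite{FO} lowered it to $9k^2+10k+5$ by reducing the problem to triangles, even cycles and linear hypergraphs. For the last of these they showed that
\begin{equation}\label{eq-lin}
\extrilin(n,C^{(3)}_{2k+1})\le2kn^{1+1/k}+9kn.
\end{equation}
The same bound holds for every $r\ge3$, since we may shrink each hyperedge to a triple. Further improvements are due to Jiang and Ma~\cite{JM}, to Gerbner, Methuku, Palmer and Vizer~\cite{GMP,GMV}, and to Gerbner~\cite{Ger}. Combined with~\eqref{he}, they give the coefficient $O_r(k^{r-3/2}\sqrt{\log k})$. Our main result is the following.

\begin{thm}\label{thm-main}
For $r\ge3$, $k\ge5$, $\ell\in\{2k,2k+1\}$ and $n>n_0(k,r)$,
\[
\ex_r(n,C^{(r)}_\ell)\le\Bigl(\frac{k^{r-3/2}}{2(r-1)!}+18k^{r-2}\Bigr)n^{1+1/k}.
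\]
In particular, $\ex_3(n,C^{(3)}_\ell)\le(\frac14k^{3/2}+18k)n^{1+1/k}$.
\end{thm}

\begin{proof}
Gerbner and Palmer~\cite{GP} proved that
\[
\ex_r(n,C_{2k}^{(r)})\le N(n,C_{2k}\,;K_r)+\ex(n,C_{2k}),
\]
and Gerbner~\cite[Theorem 1.1(i)]{Ger}, refining the reduction of~\cite{FO}, proved that
\[
\ex_r(n,C^{(r)}_{2k+1})\le N(n,C_{2k+1}\,;K_r)+2^{r-1}\ex(n,C_{2k})+\exrlin(n,C^{(r)}_{2k+1}).
\]
Now apply Theorems~\ref{thm-graph} and~\ref{thm-clique} and inequality~\eqref{eq-lin}, and note that $2^{r-2}\sqrt k+2k<3k^{r-2}$.
\end{proof}

The $r$-cliques of a $C_\ell$-free graph form a hypergraph with no Berge cycle of length $\ell$. So~\eqref{eq-lower} applies to $\ex_r(n,C_\ell^{(r)})$, and the leading constant in Theorem~\ref{thm-main} is best possible in the same conditional sense. We have not optimized the second term. For small $k$ one does better by inserting~\eqref{eq-graph} into the bounds of~\cite{Ger,GMP,GMV}, and this improves them for every $k\ge4$.

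\section{Counting Walks in $C_{2k}$-free Graphs}\label{sec-walks}

In this section and the next we fix integers
\[
k\ge4,\qquad h\ge2k,\qquad \min\{5,k\}\le q\le k.
\]
Implied constants depend only on $k$ and $h$, unless stated otherwise. A pair of vertices is \emph{heavy} if it has at least $h$ common neighbors. A cycle of length $2q$ is \emph{heavy} if it contains at least $q/2$ edge-disjoint paths of length two whose ends form heavy pairs. A graph is \emph{$(q,h)$-admissible} if it contains no $C_{2k}$ and no heavy cycle of length $2q$. For $q=k$ this just means $C_{2k}$-free. Smaller values of $q$ are needed only in Section~\ref{sec-cliques}.

\begin{prop}\label{prop-walks}
Let $G$ be a $(q,h)$-admissible graph with maximum degree at most $\Delta$, where $\Delta\ge1$. Let $x$ be a vertex, and let $V_i$ be the set of vertices at distance $i$ from $x$. Then the number of walks of length $k$ starting at $x$ is at most
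\[
(q-1)^{\lfloor k/2\rfloor}|V_k|+O(\Delta^{k-1/3}).
\]
\end{prop}

The proof uses a breadth-first search tree, as in~\cite{BS,V,P}, and the idea of Bukh and Jiang~\cite{BJ} to look at three consecutive levels. Instead of finding a dense subgraph in these levels, we show that almost every vertex has at most $q-1$ paths leading two levels back.

We need a result of Pikhurko~\cite[Lemma 2.2 and Claim 3.1]{P}. For $i\le k-1$, neither $G[V_i]$ nor the bipartite graph $G[V_i,V_{i+1}]$ contains a bipartite subgraph of minimum degree at least $k$. Consequently every subgraph $F$ of one of these graphs satisfies
\begin{equation}\label{eq-sparse}
e(F)\le2k|V(F)|.
\end{equation}
We also use the following simple relative of the lemma on cycles with a chord from~\cite{BS,V}.

\begin{lem}\label{lem-color}
Let $\Gamma$ be a connected graph of minimum degree at least $2k$ with a nonconstant vertex coloring, and let $1\le t\le k$. Suppose that the two ends of every path with $t$ edges have the same color. Then $t$ is even and the coloring is a proper $2$-coloring.
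\end{lem}

\begin{proof}
Let $u$ and $u'$ have a common neighbor $w$. Greedily choose a path with $t-1$ edges that starts at $w$ and avoids $u$ and $u'$. Its last vertex has the color of $u$ and also that of $u'$. Hence the ends of every walk of even length have the same color. As $\Gamma$ is connected and the coloring is nonconstant, $\Gamma$ is bipartite and its two sides are the color classes. So $t$ is even.
\end{proof}

For $v\in V_i$, $i\ge1$, let $P(v)=N(v)\cap V_{i-1}$ be the set of \emph{predecessors} of $v$. Choose a parent $f(v)\in P(v)$ for each $v$. This defines a tree $T$ rooted at $x$, and the words ancestor and descendant refer to $T$. The \emph{branches} at a vertex $a$ are the subtrees rooted at its children.

When we build a cycle of length at most $2k$, we may pass from one vertex of a heavy pair to the other by a \emph{heavy step} of length two. The middle vertices of these steps are chosen last. Since $h\ge2k$, they can be chosen distinct and off the rest of the cycle. Closing a path through $T$ gives the following rule.
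\begin{itemize}
\item[$(*)$] If the lowest common ancestor of $y,y'\in V_i$ lies in $V_{i-j}$, where $1\le j<k$, then $y$ and $y'$ are not joined by a path of length $2(k-j)$ which, apart from the middle vertices of heavy steps, lies in $V_i\cup V_{i+1}$.
\end{itemize}

If $u\in V_i$ has at least two predecessors, fix one of them, $g(u)\ne f(u)$. The \emph{label} of $u$ is the pair formed by $g(u)$ and the lowest common ancestor of $f(u)$ and $g(u)$. Call $u$ \emph{lonely} if it has a label and no other vertex has the same label. For $i\le k$ there are at most $k|V_{i-1}|$ lonely vertices in $V_i$.

For $0\le i\le k-1$, call $z\in V_{i+1}$ \emph{constrained} if $|P(z)|\le4k$ and at least one of the following holds.
\begin{itemize}
\item[(a)] $|P(z)|\ne2$.
\item[(b)] Some predecessor of $z$ has at least two predecessors and is not lonely.
\item[(c)] $i\le k-2$, and $z$ forms a heavy pair with another vertex of $V_{i+1}$.
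\end{itemize}
Let $\SSS_i$ be the family of the distinct sets $P(z)$, where $z\in V_{i+1}$ is constrained.

\begin{lem}\label{lem-few}
$|\SSS_i|=O(|V_i|)$ for $0\le i\le k-1$.
\end{lem}

\begin{proof}
Join two vertices of $V_i$ if they lie in a common member of $\SSS_i$. The members of $\SSS_i$ are cliques of this graph. If the graph is $C$-degenerate, it has at most $2^C|V_i|$ nonempty cliques. So suppose that it has a subgraph of minimum degree greater than $C$, where $C=C(k)$ is large.

To each edge $uu'$ of this subgraph assign a constrained vertex $z$ with $u,u'\in P(z)$, called its \emph{link}. A vertex is the link of at most $\binom{4k}2$ edges. Keeping one edge for each link, we find a connected subgraph $\Gamma$ of minimum degree at least $2k$ whose edges have distinct links. A path with $t$ edges in $\Gamma$ gives a path of length $2t$ in $G[V_i,V_{i+1}]$. From any vertex of $\Gamma$ we can greedily grow a path with up to $k$ edges that avoids three other prescribed vertices or links.

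Let $a\in V_{i-j}$ be the lowest common ancestor of $V(\Gamma)$, so $1\le j\le i$. Color the vertices of $\Gamma$ by their branches at $a$. By $(*)$ and Lemma~\ref{lem-color}, the number $t=k-j$ is even and the coloring is a proper $2$-coloring. Both color classes have more than one vertex, so $j\ge2$. Fix an edge $uu'$ of $\Gamma$ with link $z$.

\smallskip
\emph{Suppose that $z$ satisfies} (a) \emph{or} (c).
In case (a), let $y$ be a third predecessor of $z$ and put $c=1$. Otherwise let $z'\in V_{i+1}$ form a heavy pair with $z$, let $y\in P(z')$, and put $c=2$. In both cases $c\le k-i$, and $y$ is joined to each vertex of $\{u,u'\}\setminus\{y\}$ by a path of length $2c$. This path goes through $z$, or through $z'$, a heavy step and $z$. We extend it in $\Gamma$, avoiding $y$, $z$ and $z'$.

If $y$ is not a descendant of $a$, let $V_{i-j'}$ contain the lowest common ancestor of $y$ and $a$. Going from $y$ to $u$ and then along $k-j'-c\ge0$ edges of $\Gamma$ contradicts $(*)$.

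If $y$ is a descendant of $a$, go from $y$ to $u$ or to $u'$, and then along $t-c$ edges of $\Gamma$. When $y\notin\{u,u'\}$, the two choices end in different branches, so one of them ends outside the branch of $y$. When $y\in\{u,u'\}$, we have $c=2$, so $t-c$ is even and the one available choice ends outside the branch of $y$. Again this contradicts $(*)$.

\smallskip
\emph{Suppose that $z$ satisfies neither.}
Then $P(z)=\{u,u'\}$ and (b) holds, say for $u$. We claim that $w=g(u)$ lies in the branch of $u$. If not, let $V_{i-j'}$ contain the lowest common ancestor of $w$ and $a$, so $j\le j'\le i$. Go from $u$ along $k-j'\ge1$ edges of $\Gamma$ to a vertex $u''$. The lowest common ancestor of $w$ and $u''$ also lies in $V_{i-j'}$. This is clear if $j'>j$. If $j'=j$, it holds because $t$ is even, so that $u''$ is in the branch of $u$. The tree path from $u''$ to $w$ has length $2j'-1$, and with the edge $wu$ it completes a $C_{2k}$. This proves the claim.

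It follows that the lowest common ancestor of $f(u)$ and $w$ lies in the branch of $u$. Let $u^*\ne u$ have the same label as $u$. Then $w$ is a predecessor of $u^*$, and $f(u^*)$ is a vertex of the branch of $u$ different from $w$. Start with the path $u^*wu$ and continue along $t-1$ edges of $\Gamma$, avoiding $u^*$. As $t-1$ is odd, we end in another branch. The tree path from there to $u^*$ has length $2j$ and avoids $w$. We obtain a cycle of length $2+2(t-1)+2j=2k$, a contradiction.
\end{proof}

Put $K=\Delta^{1/3}$. Call $v\in V_i$, $1\le i\le k$, \emph{exceptional} if one of the following holds.
\begin{itemize}
\item[(E1)] $v$ is lonely or has more than $4k$ predecessors.
\item[(E2)] $v$ is constrained and the set $P(v)$ has fewer than $h$ common neighbors.
\item[(E3)] $i\le k-1$ and $v$ lies in more than $K$ members of $\SSS_i$.
\end{itemize}
By~\eqref{eq-sparse}, at most $|V_{i-1}|$ vertices of $V_i$ have more than $4k$ predecessors. By Lemma~\ref{lem-few}, (E2) holds for $O(|V_{i-1}|)$ vertices and (E3) for $O(|V_i|/K)$ vertices. Since $|V_i|\le\Delta^i$, there are $O(\Delta^{i-1/3})$ exceptional vertices in $V_i$.

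If $v$ is constrained and not exceptional, then all pairs in $P(v)$ are heavy, and $|P(v)|\le q-1$ because there is no heavy $2q$-cycle. Every other non-exceptional vertex $v\ne x$ in these levels has exactly two predecessors. So in all cases $|P(v)|\le q-1$.

For $z\in V_{i+2}$ let $\pi(z)=\sum_{v\in P(z)}|P(v)|$ be the number of paths of length two from $z$ to $V_i$. Let $Z_{i+2}$ be the set of those $z\in V_{i+2}$ with $\pi(z)\ge q$ for which $z$, its predecessors, and their predecessors are all non-exceptional.

\begin{lem}\label{lem-two}
$|Z_{i+2}|=O(\Delta^{i+2-1/3})$ for $0\le i\le k-2$.
\end{lem}

\begin{proof}
For $z\in Z_{i+2}$ write $P(z)=\{v_1,\dots,v_D\}$, where $|P(v_1)|\ge\dots\ge|P(v_D)|$. Put $A=P(v_1)$ and $p=|A|$. Since $D,p\le q-1$ and $\pi(z)\ge q$, we have $D,p\ge2$. Put $B=P(v_2)$ and $s=|B|$. Then
\begin{equation}\label{eq-pDs}
p\ge s\ge1,\qquad p+(D-1)s\ge q.
\end{equation}
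The vertex $z$ satisfies (b), so all pairs in $P(z)$ are heavy. Hence $v_1$ and $v_2$ satisfy (c). Therefore $A,B\in\SSS_i$, and all pairs inside $A$ and all pairs inside $B$ are heavy.

Let $u\in A$ and $u'\in B$ be distinct, and let $2\le c\le D$. There is a path of length $2c$ that goes from $u$ to $v_1$, then by $c-1$ heavy steps within $P(z)$ to $v_2$, and then to $u'$. We call it a \emph{crossing} through $z$. Heavy steps make up at least half of its length.

Take a maximal subset of $Z_{i+2}$ whose members have pairwise disjoint sets $P(z)$. Every vertex of $Z_{i+2}$ has a neighbor in one of these sets. So, by the pigeonhole principle, there is a set $Z'\subseteq Z_{i+2}$ with $|Z_{i+2}|\le k^4\Delta|Z'|$ whose members have pairwise disjoint sets $P(z)$ and the same triple $(D,p,s)$. It suffices to prove that $|Z'|=O(K^2|V_i|)$. Suppose that $|Z'|>CK^2|V_i|$ for a large constant $C$.

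\smallskip
\emph{Case 1: some $k$ members of $Z'$ have the same pair $(A,B)$.}
We may then use up to $k$ crossings between $A$ and $B$, each through a different member. We build a heavy $2q$-cycle. Put
\[
s_1=|A\cap B|,\qquad s_2=|B\setminus A|,\qquad t=\min\{s_2,\lfloor q/4\rfloor\}.
\]
Note that $|A\setminus B|\ge s_2$. If $t\ge1$, start with a cycle of $2t$ crossings of length $4$ that alternates between $t$ vertices of $A\setminus B$ and $t$ vertices of $B\setminus A$. If $t=0$, start with two vertices of $A$ joined by two heavy steps. In either case the length is at most $2q$. Orient the cycle and fix a vertex $u_0\in A$ on it.

We lengthen the cycle in three stages. First insert the missing vertices of $A$ one at a time just before $u_0$. The step or crossing that ended at $u_0$ now ends at the new vertex, and a heavy step leads from there to $u_0$. After this, every vertex of $A\cap B$ is followed by a heavy step to a vertex of $A$. Next replace these $s_1$ steps, one at a time, by crossings of length $4$. Finally lengthen the crossings, two units at a time, until all have length $2D$. Each operation adds $2$ to the length, and the final length would be $2M$, where
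\[
M=p+(D-1)s_1+(2D-1)t.
\]

We check that $M\ge q$. If $t=s_2$, this follows from~\eqref{eq-pDs}. Otherwise $t=\lfloor q/4\rfloor\ge1$ and $p\ge s_2\ge t+1$. For $D\ge3$ we get $M\ge6t+1\ge4t+3\ge q$. For $D=2$, \eqref{eq-pDs} gives $p\ge\lceil q/2\rceil$, so $M\ge\lceil q/2\rceil+3\lfloor q/4\rfloor\ge q$.

Stop when the length is exactly $2q$. At that moment there are at most $q/2$ crossings and at least $q/2$ heavy steps. So the cycle is heavy, a contradiction.

\smallskip
\emph{Case 2: every pair $(A,B)$ occurs fewer than $k$ times.}
There are at least $|Z'|/k$ distinct pairs. The vertices of the sets in these pairs do not satisfy (E3), so each such set meets at most $kK$ members of $\SSS_i$. By Lemma~\ref{lem-few}, only $O(K|V_i|)$ pairs have $A\cap B\ne\emptyset$, and we discard them. Order the sets in the remaining pairs at random, and keep a set if it comes before all other sets that meet it. The kept sets are pairwise disjoint, so there are at most $|V_i|$ of them. Both sets of a given pair are kept with probability at least $(2kK)^{-2}$.

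Regard the pairs as edges of a graph whose vertices are the kept sets. For large $C$ and a suitable ordering, this graph has a connected subgraph $\Gamma$ of minimum degree at least $2k$. Each edge of $\Gamma$ joins a set of size $p$ to a set of size $s$, and has its own member of $Z'$ to provide crossings.

Choose a representative in each set of $\Gamma$. Let $a\in V_{i-j}$ be the lowest common ancestor of the representatives, and color each set by the branch of its representative at $a$. Put $\mu=k-j$, so that $2\le\mu\le k-1$. Let $t$ be the largest odd integer with $2t\le\mu$. By Lemma~\ref{lem-color}, $\Gamma$ has a path with $t$ edges whose ends have different colors.

Follow this path in $G$ from the first representative to the last, using $t$ crossings and any available number of heavy steps inside the sets. We obtain paths of all even lengths from $4t$ to $4t+2\sigma$, where
\[
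\sigma=(D-2)t+\frac{t+1}2(p+s-2)\ge D+p+s-4.
\]
If $q\ge5$, then~\eqref{eq-pDs} and $D,p\ge2$ force $D+p+s\ge7$, so $\sigma\ge3\ge\mu-2t$. If $q=4$, then $k=4$ and $\sigma\ge1\ge\mu-2t$. So one of these paths has length $2\mu$, contradicting $(*)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-walks}]
Call $v\in V_i$, $i\le k$, \emph{good} if no shortest path from $x$ to $v$ contains an exceptional vertex or a vertex of $Z_2\cup\dots\cup Z_k$. Since the degrees are at most $\Delta$, all but $O(\Delta^{i-1/3})$ vertices of $V_i$ are good. The predecessors of a good vertex are good, and every good vertex $z$ at distance at least two from $x$ has $\pi(z)\le q-1$. By induction, a good vertex of $V_i$ is reached from $x$ by at most $(q-1)^{\lfloor i/2\rfloor}$ shortest paths. So there are at most $(q-1)^{\lfloor k/2\rfloor}|V_k|$ walks $x=x_0,x_1,\dots,x_k$ in which each $x_i$ is a good vertex of $V_i$.

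For any other walk, let $i$ be the first index at which this fails. The edge $x_{i-1}x_i$ goes from $V_{i-1}$ to $V_{i-2}\cup V_{i-1}$ or to a vertex of $V_i$ that is not good. By~\eqref{eq-sparse} there are $O(\Delta^{i-1/3})$ such edges. There are $O(1)$ choices for the part of the walk before this edge and at most $\Delta^{k-i}$ for the part after it. This gives $O(\Delta^{k-1/3})$ walks.
\end{proof}

\section{The Number of Edges}\label{sec-edges}

We pass from walks to edges by the Blakley--Roy inequality~\cite{BR}. If $M$ is a symmetric matrix with nonnegative entries and $\xi$ is a nonnegative unit vector, then
\begin{equation}\label{eq-BR}
\xi^{\top}M^k\xi\ge(\xi^{\top}M\xi)^k.
\end{equation}

\begin{prop}\label{prop-edges}
A $(q,h)$-admissible graph $G$ on $n$ vertices has at most $\bigl(\frac12(q-1)^{\lfloor k/2\rfloor/k}+o(1)\bigr)n^{1+1/k}$ edges.
\end{prop}

\begin{proof}
Fix $0<\varepsilon<1/2$, and let $S$ consist of the $\lceil\varepsilon n\rceil$ vertices of largest degree. The other vertices can be split into at most $1/\varepsilon$ sets of size at most $|S|$. By~\eqref{pik}, for large $n$ the number of edges meeting $S$ is at most
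\[
\varepsilon^{-1}\ex(2|S|,C_{2k})=O(\varepsilon^{1/k}n^{1+1/k}).
\]
Delete these edges. The remaining graph $G'$ is admissible, and its maximum degree is at most $2e(G)/|S|=O(n^{1/k}/\varepsilon)$. Apply~\eqref{eq-BR} to the adjacency matrix of $G'$ and a constant vector, and sum Proposition~\ref{prop-walks} over all $x$. We get
\[
n\bigl(2e(G')/n\bigr)^k\le(q-1)^{\lfloor k/2\rfloor}n^2+o(n^2).
\]
Let $n\to\infty$ and then $\varepsilon\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-graph}]
Inequality~\eqref{eq-graph} is the case $q=k$, $h=2k$ of Proposition~\ref{prop-edges}. For~\eqref{eq-bip}, let $G$ have parts $X$ and $Y$ of sizes $m$ and $n$, and form $G'$ as above. Let $W$ be the number of walks of length $k$ in $G'$ that start in $X$. As $k$ is odd, they end in $Y$. Apply~\eqref{eq-BR} with $\xi$ equal to $(2m)^{-1/2}$ on $X$ and to $(2n)^{-1/2}$ on $Y$. Together with Proposition~\ref{prop-walks} this gives
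\[
\frac{e(G')^k}{(mn)^{(k-1)/2}}\le W\le(k-1)^{(k-1)/2}mn+o(n^2),
\]
and~\eqref{eq-bip} follows as before.
\end{proof}

\section{Counting Cliques in $C_{2k}$-free and $C_{2k+1}$-free Graphs}\label{sec-cliques}

From now on $k\ge5$ and $r\ge3$. We use Luo's extension~\cite{Luo} of the Erd\H os--Gallai theorem. If a graph $F$ has no path on $p\ge4$ vertices, then for $s\ge1$
\begin{equation}\label{eq-luo}
N(F\,;K_s)\le\frac{|V(F)|}{p-1}\binom{p-1}{s}.
\end{equation}

Let $G$ be $C_{2k}$-free or $C_{2k+1}$-free, and let $d(e)$ be the number of triangles containing the edge $e$. No neighborhood in $G$ contains a path on $2k$ vertices. So~\eqref{eq-luo} and $2^{s-1}\le s!$ give
\begin{equation}\label{eq-nbhd}
N(G[X]\,;K_s)\le k^{s-1}|X|\qquad\text{whenever }X\subseteq N(v)\text{ for some }v.
\end{equation}
In particular, an edge $e$ lies in at most $k^{r-3}d(e)$ copies of $K_r$, and
\begin{equation}\label{eq-crude}
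\sum_e d(e)\le2k\,e(G),\qquad r\,N(G\,;K_r)\le2k^{r-2}e(G).
\end{equation}

We first reduce the odd case to the even case. Splitting the vertex set to obtain a $C_{2k}$-free graph is an idea used in~\cite{GLi,FO,AS}. Here we make the split very unbalanced, so that few cliques are lost.

\begin{lem}\label{lem-odd}
$N(n,C_{2k+1}\,;K_r)\le N(n,C_{2k}\,;K_r)+12k^{r-5/2}\ex(n,C_{2k})$.
\end{lem}

\begin{proof}
Let $G$ be $C_{2k+1}$-free. We may assume that every edge lies in a triangle. Put each vertex in a set $R$ independently with probability $\rho$. Let $G_R$ consist of the edges whose ends are outside $R$ and have a common neighbor in $R$. Then $G_R$ is $C_{2k}$-free, since one edge of a $C_{2k}$ could be rerouted through $R$. Taking $\rho=1/3$ shows that $e(G)\le\frac{27}4\ex(n,C_{2k})$.

Now take $\rho=1/(2\sqrt k)$. A copy of $K_r$ is missing from $G_R$ only if it meets $R$, or if the ends of one of its edges have no common neighbor in $R$. By~\eqref{eq-crude} and the inequality $d(1-\rho)^d\le0.37/\rho$, the expected number of missing copies is at most
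\[
r\rho\,N(G\,;K_r)+\sum_ek^{r-3}d(e)(1-\rho)^{d(e)}\le1.74\,k^{r-5/2}e(G).
\]
The lemma follows, since $1.74\cdot\frac{27}4<12$.
\end{proof}

Next we show that triangles whose edges all lie in boundedly many triangles contribute only to the second term of~\eqref{eq-clique}.

\begin{lem}\label{lem-thin}
Let $L$ be a positive integer, and let $G$ be a $C_{2k}$-free graph on $n>n_0(k,L)$ vertices. Then $G$ has at most $(3k-1)n^{1+1/k}$ triangles in which all three edges satisfy $d(e)<L$.
\end{lem}

\begin{proof}
Let $\TT_1$ be the family of these triangles. Let $\TT_j$ be its largest subfamily in which every covered edge is covered at least $j$ times, and let $F_j$ be the graph of the edges covered by $\TT_j$. We obtain $\TT_{j+1}$ from $\TT_j$ by repeatedly choosing a covered edge that lies in at most $j$ remaining triangles and deleting these triangles. Hence
\[
|\TT_1|\le\sum_{j\ge1}j\bigl(e(F_j)-e(F_{j+1})\bigr)=\sum_{j\ge1}e(F_j).
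\]
For a vertex $u$ let $\Lambda_u$ be the graph on $N_{F_j}(u)$ with edge set $\{ww':uww'\in\TT_j\}$. All its degrees are at least $j$ and less than $L$. Thus each of its vertices starts a path with $j$ edges. In particular, $F_j$ is empty for $j\ge2k-2$.

Let $j\le2k-3$, and put
\[
h=2kL^{2k}+1,\qquad q=\max\{5,\lceil4k/(j+4)\rceil\}\le k.
\]
We claim that $F_j$ is $(q,h)$-admissible. Let $\{u,u'\}$ be a heavy pair of $F_j$, and let $X$ be a set of at most $2k$ vertices containing $u$ and $u'$. At most $2kL^{2k}$ vertices of $\Lambda_u$ are within distance $j$ of $X$ in $\Lambda_u$. So some common neighbor $w_0$ of $u$ and $u'$ in $F_j$ is farther away. Take a path $w_0\dots w_j$ in $\Lambda_u$. For each $0\le c\le j$, the path $u'w_0\dots w_cu$ has length $c+2$, and its interior avoids $X$.

Now suppose that $F_j$ has a heavy $2q$-cycle. Replace its paths of length two with heavy ends, one at a time, by such longer paths. In this way we can increase its length by any amount up to $\min\{jq/2,\,2k-2q\}$. Since $2q+jq/2\ge2k$, we obtain a $C_{2k}$ in $G$. This proves the claim.

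By Proposition~\ref{prop-edges}, $e(F_j)\le\bigl(\max\{1,\sqrt{k/(j+4)}\}+o(1)\bigr)n^{1+1/k}$. The sum of these maxima over $1\le j\le2k-3$ is at most $(2k-4\sqrt k)+(k+1)$, which is less than $3k-1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-clique}]
We show that every $C_{2k}$-free graph $G$ on $n>n_0(k,r)$ vertices satisfies
\begin{equation}\label{eq-even}
N(G\,;K_r)\le\frac{k^{r-2}}{(r-1)!}\,e(G)+9k^{r-2}n^{1+1/k}.
\end{equation}
Theorem~\ref{thm-graph} gives $\ex(n,C_{2k})\le\frac12\sqrt k\,n^{1+1/k}$ for large $n$. So~\eqref{eq-even} and Lemma~\ref{lem-odd} imply~\eqref{eq-clique}. Below, a clique means a copy of $K_r$, and implied constants depend only on $k$ and $r$.

Fix a large integer $J\ge2k$, and put $L_1=J$ and $L_{j+1}=L_j^r$. A clique has $\binom r2$ edges, so by~\eqref{eq-crude} there is an $L\in\{L_1,\dots,L_J\}$ such that only $O(e(G)/J)$ cliques contain an edge with $L\le d(e)<L^r$. Discard these cliques. Call an edge \emph{thin} if $d(e)<L$ and \emph{thick} if $d(e)\ge L^r$. By~\eqref{eq-crude}, the number $b$ of thick edges is at most $2k\,e(G)/L^r$.

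For a vertex $v$, let $H_v$ be the graph, without isolated vertices, formed by the thick edges $uu'$ for which $vu$ and $vu'$ are thin edges. It has no path on $k$ vertices. Otherwise we could subdivide each edge of the path by a new common neighbor and close it through $v$, obtaining a $C_{2k}$. Call an edge $uv$ \emph{two-sided} if $u\in V(H_v)$ and $v\in V(H_u)$.

We claim that there are at most $4kLb$ two-sided edges. Define a graph whose nodes are the $2b$ ordered thick edges. For each two-sided edge $uv$ choose $uu'\in E(H_v)$ and $vv'\in E(H_u)$, and join $(u,u')$ to $(v,v')$. The neighbors $(v,v')$ of a fixed node $(u,u')$ have distinct first entries. A given vertex $y$ is the second entry of fewer than $L$ of them, because then $uy$ is thin and $v$ is a common neighbor of $u$ and $y$. So $y$ occurs in at most $L$ neighbors of the node. If the claim fails, this graph has a subgraph of minimum degree greater than $2kL$. There we greedily find a path $(u_1,u_1'),\dots,(u_k,u_k')$ whose $2k$ entries are distinct. The paths $u_1u_2'u_3u_4'\dots$ and $u_1'u_2u_3'u_4\dots$, together with the edges $u_1u_1'$ and $u_ku_k'$, form a $C_{2k}$ in $G$. This proves the claim.

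We discard three further kinds of cliques.
\begin{itemize}
\item Those with only thick edges. By~\eqref{eq-crude}, applied to the graph of thick edges, there are $O(b)$ of them.
\item Those containing a triangle with two thick edges and one thin edge. By~\eqref{eq-nbhd} there are at most $2kb$ such triangles, and each lies in at most $L^{r-3}$ cliques.
\item Those containing a two-sided edge. Such an edge is thin, so there are at most $4kLb\cdot L^{r-2}$ of these cliques.
\end{itemize}
Altogether we have discarded $O(e(G)/J)$ cliques.

In a remaining clique, being equal or joined by a thick edge is an equivalence relation, and the edges between different classes are thin. There are at least two classes. At most one class has more than one vertex, since there is no two-sided edge.

If there are exactly two classes, the clique consists of a vertex $v$ and a $K_{r-1}$ in $H_v$. By~\eqref{eq-luo}, the number of such cliques is at most
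\[
\frac{k^{r-2}}{(r-1)!}\sum_v|V(H_v)|\le\frac{k^{r-2}}{(r-1)!}\bigl(e(G)+4kLb\bigr).
\]
If there are at least three classes, then two of them are singletons $\{u\}$ and $\{v\}$. Every other vertex of the clique forms a triangle of thin edges with $uv$. Apply~\eqref{eq-nbhd} to the set of all vertices that form such a triangle with $uv$, and sum over the edges $uv$. By Lemma~\ref{lem-thin}, there are at most $3k^{r-3}(3k-1)n^{1+1/k}$ cliques of this kind. Hence, for $n$ large in terms of $k$, $r$ and $J$,
\[
N(G\,;K_r)\le\frac{k^{r-2}}{(r-1)!}\,e(G)+(9k^{r-2}-3k^{r-3})n^{1+1/k}+O(e(G)/J).
\]
Choosing $J$ large in terms of $k$ and $r$ gives~\eqref{eq-even}.
\end{proof}

\end{document}
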